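\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\rr}{\mathfrak{r}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[The dimension of elliptic measure]{On the Hausdorff dimension of elliptic measure: the sharp power of the ellipticity constant}
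\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^{n+1}$, $n\ge2$, be an arbitrary domain and let $Lu=-\dv(A\nabla u)$ be a real elliptic operator with bounded measurable coefficients and ellipticity constant $\Lambda$. We prove that the elliptic measure of $L$ is carried by a set of Hausdorff dimension at most $n+1-c\,\Lambda^{-2n}$, and at most $n+1-c\,\Lambda^{-n}$ if $A$ is symmetric, where $c>0$ depends only on $n$.

We also show that both powers are optimal. We construct domains and operators whose elliptic measures have dimension at least $n+1-C\Lambda^{-2n}(\log\Lambda)^n$ and, with symmetric coefficients, at least $n+1-C\Lambda^{-n}(\log\Lambda)^n$. This determines, up to a logarithmic factor, how Bourgain's constant for elliptic measure depends on the ellipticity, a problem posed by Albert, Badger, and Genschaw.
\end{abstract}

\maketitle
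\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^{n+1}$ be a domain and let $Lu=-\dv(A\nabla u)$, where $A$ is a real measurable matrix such that
\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^2\le A(X)\xi\cdot\xi,\qquad |A(X)\xi\cdot\eta|\le\Lambda|\xi||\eta|,\qquad \xi,\eta\in\R^{n+1},\ X\in\Omega .
\end{equation}
The Dirichlet problem for $L$ is solved by integrating the data against the elliptic measure $\omega_L$. If the boundary is rough, there may be no surface measure with which to compare $\omega_L$. Cao, Dom\'inguez, Martell, and Tradacete \cite{CDMT} therefore used a second elliptic measure $\omega_{L_0}$ as the reference. In 1-sided NTA domains with the capacity density condition, they characterized the relations $\omega_L\in A_\infty(\omega_{L_0})$ and $\omega_{L_0}\ll\omega_L$ through estimates for the solutions of $L$. This leads to a more basic question: how spread out can an elliptic measure be? The natural gauge is $\dim\omega_L$, the least Hausdorff dimension of a set of full measure.

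For the Laplacian the question is classical. In the plane, the dimension equals $1$ in simply connected domains by Makarov \cite{Mak}, and it never exceeds $1$ by Jones and Wolff \cite{JW}. In $\R^{n+1}$, Bourgain \cite{Bou} proved that it is at most $n+1-b_n$ for some $b_n>0$, while Wolff \cite{Wol} showed that it can exceed $n$. Explicit lower bounds for $b_n$ were obtained in \cite{BG,ABG}. Very recently they were improved to $b_n\ge2/3$ in \cite{Gap}, and to $b_n>1-e^{-2}$ by Badger and Jain \cite{BJ}.

Much less is known for variable coefficients. Sweezy \cite{Sw1,Sw2} showed that $\dim\omega_L$ can be arbitrarily close to $n+1$ when $\Lambda$ is large. For fixed $\Lambda$, Bourgain's argument is expected to give a gap, as was remarked in \cite{Oks,ABG}. However, it uses pointwise bounds for fundamental solutions and yields no reasonable estimate for that gap. The dependence of the optimal gap on $\Lambda$ is the subject of Challenge~10 of Albert, Badger, and Genschaw \cite{ABG}; see the discussion in \cite{G2}. In the plane, Guill\'en-Mola \cite{G1} used quasiconformal mappings to prove that the gap is at least $2/(\Lambda+1)$ for symmetric $A$, and at least a multiple of $\Lambda^{-2}$ in general. That tool is not available for $n\ge2$, where no explicit bound appears to be known.

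The goal of this paper is to find the correct power of $\Lambda$ in every dimension. To treat both classes of coefficients at once, we set
\begin{equation}\label{K}
K:=\Lambda\ \text{ in the symmetric case},\qquad K:=\Lambda^2\ \text{ in the general case}.
\end{equation}
Our first main result needs no hypothesis on the domain and no regularity of the coefficients.

\begin{theorem}\label{thm:upper}
Let $\Omega\subsetneq\R^{n+1}$, $n\ge2$, be a domain and let $Lu=-\dv(A\nabla u)$ satisfy \eqref{ell}. There is $c>0$, depending only on $n$, such that
\[
\dim\omega_L\le n+1-c\,K^{-n}.
\]
\end{theorem}

Our second main result shows that the power cannot be improved in either class.

\begin{theorem}\label{thm:lower}
Let $n\ge2$ and $\Lambda\ge2$. In each of the two cases of \eqref{K} there are a bounded domain $\Omega\subset\R^{n+1}$ and an operator $L$ satisfying \eqref{ell}, symmetric in the first case, such that
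\[
\dim\omega_L\ge n+1-C\Big(\frac{\log K}{K}\Big)^{n},
\]
where $C$ depends only on $n$.
\end{theorem}

Let $b_n(\Lambda)$ be the infimum of $n+1-\dim\omega_L$ over all domains in $\R^{n+1}$ and all $L$ satisfying \eqref{ell}. Let $b_n^{\rm sym}(\Lambda)$ be the same infimum over symmetric operators. The two theorems combine as follows.

\begin{corollary}\label{cor:b}
For $n\ge2$ and $\Lambda\ge2$,
\[
\frac{c}{\Lambda^{n}}\le b_n^{\rm sym}(\Lambda)\le C\,\frac{(\log\Lambda)^n}{\Lambda^{n}},
\qquad
\frac{c}{\Lambda^{2n}}\le b_n(\Lambda)\le C\,\frac{(\log\Lambda)^n}{\Lambda^{2n}} .
\]
\end{corollary}

\begin{remark}
The gap is thus polynomial in $\Lambda$, although the constant in Harnack's inequality is exponential. For $n\ge2$ it is much smaller than the planar bounds of \cite{G1} would suggest. We do not know whether the logarithm can be removed, and we do not track the dependence of $c$ and $C$ on $n$.
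\end{remark}

Theorem~\ref{thm:upper} also gives an obstruction to the estimates studied in \cite{CDMT}. It involves the ellipticity of $L$ alone.

\begin{corollary}\label{cor:CDMT}
Let $\Omega\subset\R^{n+1}$, $n\ge2$, be a 1-sided NTA domain satisfying the capacity density condition, and let $L_0$ and $L$ be real elliptic operators, with $L$ satisfying \eqref{ell}. Suppose that, in the sense of \cite{CDMT}, $L$ is $L^p(\omega_{L_0})$-solvable for some $p\in(1,\infty)$, or is $\mathrm{BMO}(\omega_{L_0})$-solvable, or satisfies Carleson measure estimates with respect to $\omega_{L_0}$. Then
\[
K\ge c\,(n+1-\dim\omega_{L_0})^{-1/n}.
\]
\end{corollary}

Indeed, by \cite{CDMT} each hypothesis is equivalent to $\omega_L\in A_\infty(\pom,\omega_{L_0})$. This implies that the two measures have the same null sets, and hence the same dimension.

Both theorems reflect the same picture. To spread the elliptic measure almost uniformly, the current has to cross a cube of side $1$ through a channel of width at least $1/K$. Such a channel has volume $K^{-n}$, and it is lost to the boundary.

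The proof of Theorem~\ref{thm:upper} uses only energy estimates. We select one cube by maximizing a combination of the density of $\omega_L$ and the energy of the Green function, and we count the channels inside it. As in \cite{Bou} there is a dichotomy, here between loss of energy and a form of mean porosity; compare \cite{KR}. Cut-off functions adapted to well chosen shells were used by Bella and Sch\"affner \cite{BS} to study local boundedness.

For Theorem~\ref{thm:lower} we follow David and Mayboroda \cite{DM} in prescribing a function first and reading off the coefficients afterwards. The new ingredient is a tree of thin tubes in which the current flows tangentially to the walls, so that nothing leaks, even at the branch points. The outer layer of each tube is then filled with small copies of the whole construction.

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:PDE} collects what we need about elliptic measure. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

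\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item We write $d=n+1$, where $n\ge2$. The constants $c$ and $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$ unless a subscript indicates otherwise.
\item Cubes have sides parallel to the axes. The side length of $Q$ is $\ell(Q)$, and $aQ$ is the concentric cube of side $a\ell(Q)$. The mean of $g$ over $Q$ is $g_Q$.
\item $|E|$ is the Lebesgue measure of a set, $|z|$ is the Euclidean norm of a vector, and $\|z\|=\sum_i|z_i|$. We write $t_+=\max\{t,0\}$.
\end{list}

\subsection{Dimension of measures}

\begin{definition}
For a finite Borel measure $\omega$ on $\R^d$ we set
\[
\dim\omega:=\inf\{\dim_HE:\ E\text{ is a Borel set and }\omega(\R^d\setminus E)=0\}.
\]
\end{definition}

\begin{lemma}\label{lem:frostman}
We have $\dim\omega\ge s$ if some nonzero restriction $\nu$ of $\omega$ satisfies $\nu(Q)\le C_\nu\ell(Q)^s$ for all cubes $Q$. Conversely, such a restriction exists if $\dim\omega>s$.
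\end{lemma}

\begin{proof}
The first claim is the mass distribution principle. For the second, Vitali's covering lemma shows that the set where $\sup_{r>0}r^{-s}\omega(B(x,r))=\infty$ is $\mathcal H^s$-null, so it does not carry $\omega$. Restrict $\omega$ to a set of positive measure on which this supremum is bounded.
\end{proof}

\subsection{Vector fields}\label{sec:fields}

For a locally bounded field $F$, the inequality $\dv F\ge0$ means that $\int F\cdot\nabla\varphi\le0$ for all nonnegative Lipschitz $\varphi$ with compact support. We use two standard facts.

First, a bi-Lipschitz map $\Phi$ carries a function $u$ and a field $F$ to $u\circ\Phi^{-1}$ and $(|\det D\Phi|^{-1}D\Phi\,F)\circ\Phi^{-1}$. This preserves the sign of the divergence and the flux through hypersurfaces. It changes $|F|$, $|\nabla u|$, and $F\cdot\nabla u$ by positive factors controlled by the bi-Lipschitz constant.

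Second, two fields with nonnegative divergence on adjacent regions glue to a field with nonnegative divergence, provided that along the interface the flux entering the second region is at least the flux leaving the first.

\section{Elliptic operators, elliptic measure and the Green function}\label{sec:PDE}

Let $\Omega$ be a bounded domain. For $\varphi\in C_c^\infty(\R^d)$ let $H\varphi$ be the weak solution of $Lu=0$ with $H\varphi-\varphi\in W_0^{1,2}(\Omega)$. The elliptic measure $\omega_L^X$ is the probability measure on $\pom$ for which $H\varphi(X)=\int\varphi\,d\omega_L^X$. It agrees with the one given by Perron's method; see \cite[Chapters 9 and 11]{HKM}. By Harnack's inequality, its null sets, and therefore its dimension, do not depend on $X$.

If $\Omega$ is unbounded, $\omega_L^X$ is the increasing limit, as $R\to\infty$, of the elliptic measures of $\Omega\cap B(0,R)$ restricted to $\pom\cap B(0,R)$. It is therefore enough to prove Theorem~\ref{thm:upper} for bounded domains.

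Extend $A$ by the identity outside $\Omega$ and put $M=\Lambda A^\top$. By \eqref{ell} and \eqref{K},
\begin{equation}\label{M}
M\xi\cdot\xi\ge|\xi|^2,\qquad |M\xi|^2\le K^2\,M\xi\cdot\xi .
\end{equation}
In the symmetric case the second inequality holds because $I\le M\le\Lambda^2I$. In general it follows from $|M\xi|\le\Lambda^2|\xi|$.

We work with a Green function whose pole has been smoothed. Fix a nonzero $f\in C_c^\infty(\Omega)$ with $f\ge0$. Let $g\in W_0^{1,2}(\Omega)$ solve $-\dv(M\nabla g)=f$, and extend $g$ by zero. Then $g$ is bounded and nonnegative. Set
\[
\omega:=\int\omega_L^X\,f(X)\,dX,\qquad \E(S):=\int_SM\nabla g\cdot\nabla g .
\]
The measure $\omega$ has the same null sets as $\omega_L^X$.

\begin{lemma}\label{lem:green}
The following hold.
\begin{list}{}{\leftmargin=1cm \labelwidth=1cm \itemsep=0.15cm}
\item[\textup{(a)}] $-\dv(M\nabla g)=f-\omega$ in $\R^d$.
\item[\textup{(b)}] If $\varphi$ is Lipschitz with compact support and $\varphi f=0$, then $\E(\{\varphi=1\})\le4K^2\int g^2|\nabla\varphi|^2$.
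\item[\textup{(c)}] If $f=0$ on $3Q$, then $\omega(Q)^2\le CK^2\ell(Q)^{d-2}\,\E(3Q)$.
\item[\textup{(d)}] For all $x\in\pom$ outside a set of Hausdorff dimension at most $d-2$, the means $g_Q$ tend to $0$ as $\ell(Q)\to0$ with $x\in Q$.
\end{list}
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\R^d)$ we have $\int M\nabla g\cdot\nabla H\varphi=\Lambda\int A\nabla H\varphi\cdot\nabla g=0$. Testing the equation of $g$ with $\varphi-H\varphi$ gives (a). Testing it with $g\varphi^2$ and using \eqref{M} gives
\[
\int\varphi^2M\nabla g\cdot\nabla g\le2K\Big(\int\varphi^2M\nabla g\cdot\nabla g\Big)^{1/2}\Big(\int g^2|\nabla\varphi|^2\Big)^{1/2},
\]
which implies (b). For (c), test (a) with a standard cut-off between $Q$ and $3Q$, and use \eqref{M}.

Finally, outside a set of capacity zero, every point is a Lebesgue point of $g$, and the Lebesgue values form a quasicontinuous function \cite[Chapter 4]{EG}. This function vanishes quasi-everywhere off $\Omega$ \cite[Chapter 4]{HKM}. Sets of capacity zero have dimension at most $d-2$, so (d) follows.
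\end{proof}

In the examples, the coefficients will come from the next observation.

\begin{lemma}\label{lem:matrix}
Let $\xi\ne0$ and $\zeta$ be vectors with $\zeta\cdot\xi\ge|\xi|^2$ and $|\zeta|\le K_0|\xi|$. There are matrices $M_1$ and $M_2$, depending continuously on $(\xi,\zeta)$, such that $M_1\xi=M_2\xi=\zeta$ and:
\begin{list}{}{\leftmargin=1cm \labelwidth=1cm \itemsep=0.1cm}
\item[\textup{(a)}] $M_1\eta\cdot\eta\ge|\eta|^2$ and $|M_1\eta|\le K_0|\eta|$ for all $\eta$;
\item[\textup{(b)}] $M_2$ is symmetric and $\frac12I\le M_2\le5K_0^2I$.
\end{list}
\end{lemma}

\begin{proof}
Put $\zeta'=\zeta-\xi/2$, so that $\zeta'\cdot\xi\ge|\xi|^2/2$. Take
\[
M_1=\frac{(\zeta\cdot\xi)I+\zeta\xi^\top-\xi\zeta^\top}{|\xi|^2},\qquad M_2=\frac12I+\frac{\zeta'\zeta'^\top}{\zeta'\cdot\xi}.
\]
The operator norm of $M_1$ is $|\zeta|/|\xi|$, and the other claims are immediate.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

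We assume that $\Omega$ is bounded and use the notation of Section~\ref{sec:PDE}. Let $\varepsilon\in(0,1/8)$, and then $c_0>0$, be small dimensional constants to be chosen. Let $m$ be the integer for which
\[
\eta:=8^{-m}\in\Big(\frac{\varepsilon}{8K},\frac\varepsilon K\Big],
\]
and put $b:=c_0\eta^n$ and $\beta:=(d+4)b$. If $c_0$ is small, then $b<1/2$, $\beta\le1$, and
\begin{equation}\label{small}
8^{2m\beta}\le1+C\beta m\le2 .
\end{equation}
We will show that $\dim\omega\le d-b$, which proves the theorem.

Suppose not. By Lemma~\ref{lem:frostman}, some nonzero restriction $\nu$ of $\omega$ satisfies $\nu(Q)\le C_\nu\ell(Q)^{d-b}$ for all $Q$. In this section we use the grid of half-open $8$-adic cubes, and we write $D(Q):=\nu(Q)/|Q|$.

\subsection{An extremal cube}

Consider the $8$-adic cubes with $\nu(Q)>0$ and $\ell(Q)\le\ell_*$, where $\ell_*\le1$ is so small that $f=0$ on $3Q$ for all of them. Define
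\[
\Psi(Q):=D(Q)\,\ell(Q)^{\beta}\,\E(3Q)^{-b}.
\]
By Lemma~\ref{lem:green}(c), $\E(3Q)\gtrsim K^{-2}D(Q)^2\ell(Q)^{d+2}$. Since $D(Q)\le C_\nu\ell(Q)^{-b}$, we obtain
\[
\Psi(Q)\le C_K\,D(Q)^{1-2b}\ell(Q)^{2b}\le C_{K,\nu}\,\ell(Q)^{b}.
\]
There are finitely many such cubes of each size, so $\Psi$ attains its maximum at some $Q_0$.

From now on we use only $Q_0$, its subcubes, and parts (b) and (d) of Lemma~\ref{lem:green}. After rescaling space and multiplying $\nu$ by a constant, we may assume that $\ell(Q_0)=\nu(Q_0)=1$. We say that an $8$-adic cube $R\subset Q_0$ has generation $j$ if $\ell(R)=8^{-j}$. For such a cube, maximality gives
\begin{equation}\label{max}
D(R)\le8^{\beta j}\Big(\frac{\E(3R)}{\E(3Q_0)}\Big)^{b}\le8^{\beta j}.
\end{equation}

Call a cube of generation at most $2m$ \emph{light} if $D<1/2$ on it. Let $\mathcal F$ be the family of maximal light cubes, and let $v$ be their total volume. The rest of $Q_0$ is a union of cubes of generation $2m$. Hence \eqref{max} gives $1\le v/2+(1-v)8^{2m\beta}$, and by \eqref{small},
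\begin{equation}\label{vol}
\sum_{S\in\mathcal F}|S|\le C\beta m .
\end{equation}

\begin{lemma}\label{lem:poincare}
If $P$ has generation at most $2m$ and is not light, then
\[
\int_Pg^2\le C\ell(P)^2\,\E(P).
\]
\end{lemma}

\begin{proof}
Let $\nu_P=\nu|_P/\nu(P)$. If $R\subset P$ lies $i$ generations below $P$, then \eqref{max} and \eqref{small} give
\[
\nu_P(R)\le2\cdot8^{\beta(2m+i)}8^{-di}\le4\cdot8^{-(d-1)i}.
\]
The measure $\nu$ vanishes on sets of dimension at most $d-2$. By Lemma~\ref{lem:green}(d), the means of $g$ over the cubes containing $x$ therefore tend to $0$ for $\nu_P$-a.e.\ $x$. We telescope these means and apply the Poincar\'e and Cauchy--Schwarz inequalities:
\begin{align*}
|g_P|&\lesssim\sum_{i\ge0}\ \sum_{\substack{R\subset P\\ \ell(R)=8^{-i}\ell(P)}}\nu_P(R)\,\ell(R)^{1-\frac d2}\Big(\int_R|\nabla g|^2\Big)^{1/2}\\
&\lesssim\ell(P)^{1-\frac d2}\,\E(P)^{1/2}\sum_{i\ge0}8^{i(\frac d2-1)}\,8^{-\frac{(d-1)i}2}
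\lesssim\ell(P)^{1-\frac d2}\,\E(P)^{1/2}.
\end{align*}
One more application of Poincar\'e's inequality finishes the proof.
\end{proof}

\subsection{The dichotomy}

Let $\mathcal G$ be the family of cubes of generations $0,\dots,m-1$, so that
\begin{equation}\label{total}
\sum_{Q\in\mathcal G}|Q|=m .
\end{equation}
We say that $Q\in\mathcal G$ is \emph{porous} if
\begin{equation}\label{porous}
\sum\big\{\ell(S):\ S\in\mathcal F,\ S\cap Q\ne\emptyset,\ \ell(S)\ge\eta\,\ell(Q)\big\}\ge\frac{\ell(Q)}8,
\end{equation}
and \emph{solid} otherwise.

\begin{lemma}\label{lem:porous}
We have $\sum_{Q\ \mathrm{porous}}|Q|\le C\eta^{-n}\beta m$.
\end{lemma}

\begin{proof}
The cubes of $\mathcal G$ contained in a given $S\in\mathcal F$ have total volume at most $m|S|\le\eta^{-n}|S|$. For any other porous cube $Q$, all the cubes $S$ in \eqref{porous} lie in $Q$, and $|Q|\le8\sum_S\ell(S)\ell(Q)^n$. For fixed $S$, the sum of $\ell(Q)^n$ over the cubes $Q\supset S$ with $\ell(Q)\le\ell(S)/\eta$ is at most $2(\ell(S)/\eta)^n$. Thus the total volume is at most $C\eta^{-n}\sum_{\mathcal F}|S|$, and \eqref{vol} applies.
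\end{proof}

\begin{lemma}\label{lem:solid}
If $Q$ is solid, then $\nu(\frac14Q)\ge\frac12|\frac14Q|$, and $\E(3R)\le C_1\varepsilon^2\,\E(3Q)$ for each child $R\subset\frac14Q$. Here $C_1$ depends only on $n$.
\end{lemma}

\begin{proof}
No child of $Q$ is light, since otherwise \eqref{porous} would hold. As $\frac14Q$ is a union of children, the first claim follows.

Split $Q\setminus\frac12Q$ into $1/(4\eta)$ concentric cubical shells of thickness $\eta\ell(Q)$. Each shell is a union of grid cubes $P$ of side $\eta\ell(Q)$, and these have generation less than $2m$. If such a $P$ is light, it lies in one of the cubes $S$ in \eqref{porous}. Each $S$ meets at most $\ell(S)/(\eta\ell(Q))$ shells. Since $Q$ is solid, at least half of the shells therefore contain no light cube $P$.

We can thus choose a Lipschitz function $\varphi$, constant on the boundary of each concentric cube, with the following properties. It equals $1$ on $\frac12Q$ and $0$ outside $Q$, it satisfies $|\nabla\varphi|\le8/\ell(Q)$, and $\nabla\varphi$ vanishes outside the shells that contain no light $P$. Lemmas~\ref{lem:green}(b) and~\ref{lem:poincare} give
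\[
\E(\tfrac12Q)\le CK^2\eta^2\,\E(Q)\le C_1\varepsilon^2\,\E(3Q).
\]
Finally, $3R\subset\frac12Q$ for each child $R\subset\frac14Q$.
\end{proof}

\subsection{End of the proof}

For $x\in Q_0$, let $R(x)$ be the cube of generation $m$ containing $x$, and let $N(x)$ be the number of solid cubes $Q$ with $x\in\frac14Q$. The quantity $\E(3Q)$ does not increase when we pass to a child. Hence Lemma~\ref{lem:solid} gives
\[
\E(3R(x))\le(C_1\varepsilon^2)^{N(x)}\,\E(3Q_0).
\]
Inserting this in \eqref{max}, we get
\[
b\,N(x)\log\frac1{C_1\varepsilon^2}\le\beta m\log8-\log D(R(x))\qquad\text{for $\nu$-a.e. }x\in Q_0.
\]
We integrate with respect to $\nu$. By Jensen's inequality,
\[
\int_{Q_0}\log D(R(x))\,d\nu(x)=\int_{Q_0}D(R(x))\log D(R(x))\,dx\ge0 .
\]
Using also the first claim of Lemma~\ref{lem:solid}, we conclude that
\[
\sum_{Q\ \mathrm{solid}}|Q|\le2\cdot4^d\int_{Q_0}N\,d\nu\le\frac{2\cdot4^d(d+4)\log8}{\log(1/(C_1\varepsilon^2))}\;m\le\frac m2,
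\]
once $\varepsilon$ is fixed small enough. Together with \eqref{total} and Lemma~\ref{lem:porous}, this yields
\[
\frac m2\le C\eta^{-n}\beta m\le Cc_0\,m,
\]
which is false if $c_0$ is small. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We will construct a positive supersolution of the adjoint equation that vanishes at the boundary to an order close to $2$. There are two parameters: the relative width $\rho\in(0,1/2)$ of the tubes, and the steepness $J\ge2$ of the profile across them. The constants $c$ and $C$ depend on neither.

\begin{definition}
A pair $(u,F)$ is \emph{admissible} in an open set if $u$ is positive and locally Lipschitz, $F$ is a locally bounded field with $\dv F\ge0$, and almost everywhere
\begin{equation}\label{adm}
-F\cdot\nabla u\ge c\,|\nabla u|^2>0,\qquad |F|\le C\,\frac J\rho\,|\nabla u| .
\end{equation}
\end{definition}

The constants in \eqref{adm} are those that come out of the proof of Lemma~\ref{lem:block}. One should think of $u$ as a voltage and of $F$ as a current.

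\subsection{A junction that does not leak}\label{sec:junction}

Use coordinates $(\tau,z,y)\in[-5,5]\times\R\times\R^{n-1}$, and set
\[
\rr:=\big||z|-\tau_+\big|+\|y\|,\qquad Y:=\{\rr<1\}.
\]
The set $Y$ is a tube that splits into two branches. Its \emph{inlet} is the face $\tau=-5$, and its two \emph{outlets} form the face $\tau=5$.

\begin{lemma}\label{lem:junction}
Let $w_+,w_->0$ with $w_++w_-=1$. There is a field $F_0$ on $Y$ such that
\[
|F_0|\le C,\qquad F_0\cdot\nabla\rr=0,\qquad F_0\cdot e_\tau\ge\min\{w_+,w_-\},
\]
and $\dv(\chi(\rr)F_0)=0$ for every bounded measurable $\chi$. Moreover, $F_0=e_\tau$ for $\tau<-1$, and $F_0\cdot e_\tau=w_\pm$ where $\tau>1$ and $\pm z>0$.
\end{lemma}

\begin{proof}
We build $F_0$ on each surface $\{\rr=r\}$, $0<r<1$, from a stream function. Let
\[
p(\zeta):=(r-|\zeta|)^{n-2}\,\mathbf 1_{\{|\zeta|<r\}},\qquad a:=\int_0^\infty p=\frac{r^{n-1}}{n-1},\qquad P(\tau,z):=p(|z|-\tau_+).
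\]
In the coordinates $(\tau,z,r,y/\|y\|)$, Lebesgue measure is $P\,d\tau\,dz\,dr\,d\sigma$ for a fixed measure $\sigma$ on the unit sphere of $\|\cdot\|$. Put
\[
I(\tau,z):=\int_0^zP(\tau,\zeta)\,d\zeta,\qquad T(\tau):=I(\tau,\infty)\in[a,2a].
\]
Define
\[
\Theta:=2a\,w_\pm\,\frac IT\quad\text{for }\tau\ge0,\ \pm z\ge0,\qquad \Theta:=I+a(w_+-w_-)\quad\text{for }\tau\le-1,
\]
and let $\Theta$ be affine in $\tau$ for $-1\le\tau\le0$. Then $\Theta$ is Lipschitz. The function $\partial_z\Theta$ equals $P$ times a factor in $[w_\pm,2]$. This factor is $1$ for $\tau<-1$, and it is $w_\pm$ for $\tau>1$, where $T=2a$.

We claim that $|\partial_\tau\Theta|\le2P$. For $-1<\tau<0$,
\[
|\partial_\tau\Theta|=|w_+-w_-|\,(a-|I|)\le\int_{|z|}^\infty p\le P .
\]
For $\tau>0$ we may assume that $z>0$. Then $I=\int_{-\tau}^{z-\tau}p$ and $T=\int_{-\tau}^\infty p$, so
\[
\partial_\tau\Big(\frac IT\Big)=\frac1T\Big(p(\tau)\,\frac{T-I}{T}-P\Big).
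\]
If $z\le\tau$, then $p(\tau)\le P$. If $z>\tau$, then $T-I\le rP/(n-1)$ and $p(\tau)\le r^{n-2}$, so $p(\tau)(T-I)\le aP\le TP$. In both cases $|\partial_\tau(I/T)|\le P/T$, and the claim follows.

Let the $(\tau,z)$ components of $F_0$ be $P^{-1}(\partial_z\Theta,-\partial_\tau\Theta)$. Let its $y$ component be the multiple of $y$ that makes $F_0\cdot\nabla\rr=0$. This field is bounded, and it is tangent to the sets where $r$ and $y/\|y\|$ are constant. On each such set, $PF_0$ is the rotated gradient of $\Theta$, which vanishes where $P=0$. Hence $\dv(\chi(\rr)F_0)=0$.
\end{proof}

We also need a junction with a single outlet, corresponding to $w_+=1$ and $w_-=0$. For it we replace $|z|$ by $z$ in the definition of $\rr$, and we take $F_0=(1,\mathbf 1_{\{\tau>0\}},0)$.

Next we bend the branches. Let $\theta(\tau)$ equal $1$ for $|\tau|\le2$, vanish at $\pm5$, and be affine in between. Define
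\[
\Phi(\tau,z,y):=
\begin{cases}
\big(\tau-\theta(\tau)|z|,\ z,\ y\big),&\tau\le2,\\[2pt]
\big(\tau-|z|,\ (\sgn z)\,[\tau+\theta(\tau)(|z|-\tau)],\ y\big),&\tau\ge2 .
\end{cases}
\]
In the case of a single outlet we again write $z$ for $|z|$. The map $\Phi$ is bi-Lipschitz on $Y$, and it is an isometry on the inlet and on each outlet. In the image coordinates $(t,z,y)$, the set $\Phi(Y)$ is T-shaped or L-shaped and lies in $\{-5\le t<1,\ |z|\le5\}$. The inlet becomes $\{t=-5,\ |z|+\|y\|<1\}$, and the outlets become $\{z=\pm5,\ |t|+\|y\|<1\}$. On each of these faces, $\rr$ is the $\|\cdot\|$-distance to the center of the face.

\subsection{The tree}

Let $B_0=[-\frac12,\frac12]^d$ be the box of generation $0$. A box $B$ of generation $k$, with center $x_B$, is cut into two congruent children by the hyperplane orthogonal to $e_i$, where $i\equiv k+1\pmod d$. Its sides lie between $\ell_k/2$ and $2\ell_k$, where
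\[
\ell_k:=2^{-k/d}.\qquad\text{We also set}\qquad\rho_k:=\max\{\rho,\ \ell_k^{1/d}\}.
\]
Let $\Gamma_B$ be the segment joining the centers of the two children, and let $\Gamma_*$ be the segment from $-2e_d$ to $0$. We will use two facts.

\begin{list}{}{\leftmargin=1.2cm \labelwidth=1.2cm \itemsep=0.1cm}
\item[(G1)] $\dist(\Gamma_B,\partial B)\ge\ell_k/8$.
\item[(G2)] $\Gamma_B$ does not meet the interior of any box of generation at least $k+2$, since it lies in the hyperplane that cuts both children of $B$. Likewise, $\Gamma_*$ does not meet the interior of any box of generation at least $1$.
\end{list}

We will thicken $\Gamma_B$ into a tube of width about $\rho_k\ell_k$. The small boxes in its way have to be discarded, and the next lemma shows that this costs little.

\begin{lemma}\label{lem:tree}
There are $\alpha\in[2-\rho^n,2)$ and weights $\nu(B)\ge0$ with the following properties. Call $B$ \emph{alive} if $\nu(B)>0$.
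\begin{list}{}{\leftmargin=1cm \labelwidth=1cm \itemsep=0.1cm}
\item[\textup{(a)}] $B_0$ is alive, and so is the parent of any alive box. If $B'$ and $B''$ are the children of $B$, then $\nu(B)\le\nu(B')+\nu(B'')$.
\item[\textup{(b)}] If $B$ is alive of generation $k$, then $\nu(B)\approx\ell_k^{\,n-1+\alpha}$.
\item[\textup{(c)}] Let $B\neq\widetilde B$ be alive, of generations $k\le\widetilde k$, with $B$ not the parent of $\widetilde B$. Then $\dist(\Gamma_B,\Gamma_{\widetilde B})\ge c\rho_k\ell_k$. Also $\dist(\Gamma_*,\Gamma_B)\ge c$ for all alive $B\ne B_0$.
\end{list}
\end{lemma}

\begin{proof}
Let $q=2^h$, and then $m_*\ge2$, be large integers depending only on $n$. The boxes of generation $jhd$ are cubes of side $q^{-j}$, which we call cubes of \emph{level} $j$. Put
\[
\sigma_j:=\rho_{jhd}=\max\{\rho,q^{-j/d}\},\qquad m_j:=m_*+\lfloor\log_q(1/\sigma_j)\rfloor .
\]
For a cube $Q$ of level $j$, let $S_Q$ be the union of the segments $\Gamma_B$ with $B\subset Q$ of generation less than $(j+1)hd$. If $j=0$ we add $\Gamma_*\cap B_0$. Note that $S_Q$ is a union of edges of cubes of level $j+2$.

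Let $Z_Q$ be the union of the closed cubes of level $j+m_j$ that lie in $Q$ and meet $S_Q$. If $m_*$ is large, then
\begin{equation}\label{ZQ}
|Z_Q|\le C_q\,q^{-nm_j}|Q|\le\tfrac18\,q^{-d}\sigma_j^n\,|Q| .
\end{equation}
For a cube $R$ of level $j$, let $W(R)$ be the volume of the part of $R$ not covered by the sets $Z_Q$ with $Q\supseteq R$.

We claim that $W(R)=0$ or $W(R)\ge|R|/2$. Suppose that $R$ is not contained in any of these sets $Z_Q$, since otherwise $W(R)=0$. By \eqref{ZQ}, the cubes $Q\supseteq R$ of levels $j$ and $j-1$ remove at most $|R|/4$. A cube $Q\supset R$ of level $k\le j-2$ removes a positive volume only if $k+m_k=j+i$ for some $i\ge1$, and at most one $k$ corresponds to each $i$. Since $S_Q$ meets $R$ only along the edges of $R$, the volume removed is at most $d2^nq^{-ni}|R|$. These terms add up to at most $|R|/4$ if $q$ is large. This proves the claim.

Let $R'$ run over the cubes of level $j+1$ in $R$. If $W(R)>0$, then the claim and \eqref{ZQ} give
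\[
\sum_{R'}W(R')\ge W(R)-\sum_{R'}|Z_{R'}|\ge\Big(1-\frac{\sigma_j^n}4\Big)W(R)\ge\frac{W(R)}{1+\sigma_j^n}.
\]
Define
\[
\nu(R):=W(R)\prod_{0\le i<j}(1+\sigma_i^n).
\]
For a box $B$ lying strictly between levels $j$ and $j+1$, let $\nu(B)$ be the sum of $\nu(R')$ over the cubes $R'\subset B$ of level $j+1$. Then (a) holds. Since $\rho^n\le\sigma_i^n\le\rho^n+q^{-in/d}$, the product above is comparable to $(1+\rho^n)^j$. Hence (b) holds with $\alpha=2-\log_q(1+\rho^n)$.

We turn to (c). If $\widetilde B\not\subset B$, we use (G1). Otherwise $\widetilde k\ge k+2$. Let $Q\supseteq B$ be the cube of level $j$, where $jhd\le k<(j+1)hd$. Then $q^{-j-m_j}\approx\rho_k\ell_k$. If $\ell_{\widetilde k}\ge q^{-j-m_j}$, the claim follows from (G1) and (G2). If not, $\widetilde B$ lies in an alive cube of level $j+m_j$. That cube does not meet $S_Q\supset\Gamma_B$, so its distance to $\Gamma_B$ is at least its side length. The same argument applies to $\Gamma_*$.
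\end{proof}

\subsection{The building block}

Write the points of $\R^d$ as $X=(z,t)\in\R^n\times\R$, and let
\[
\Q:=[-3d,3d]^d,\qquad \C:=\{\|z\|\le2d,\ |t|\le2\}.
\]

\begin{lemma}\label{lem:block}
Let $\alpha$ be as in Lemma~\ref{lem:tree}. There are a relatively open set $D\subset\Q$ and a relatively closed subset $D_b$ of $D$, such that $D\supset\Q\setminus\C$, $D_b\subset\C$, and $\C\setminus D$ has interior points. They have the following property, where $\delta:=\dist(\cdot\,,\Q\setminus D)$.

For every $1$-Lipschitz function $h:\partial\Q\to[3,4]$ there are a locally Lipschitz function $u:D\to(0,4]$, with $u=h$ on $\partial\Q$, and a field $F$ on $D\setminus D_b$, such that:
\begin{list}{}{\leftmargin=1cm \labelwidth=1cm \itemsep=0.1cm}
\item[\textup{(i)}] $(u,F)$ is admissible in the interior of $D\setminus D_b$, and $F$ enters $\Q$ through $\partial\Q$ with normal component at least $c$;
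\item[\textup{(ii)}] $|\nabla u|\le CJu/\delta$ in $D$;
\item[\textup{(iii)}] $u\le C\rho^{-n}\delta^\alpha$ in $D$, and $u\le C(2/3)^J\rho^{-n}\delta^\alpha$ in $D_b$.
\end{list}
\end{lemma}

\begin{proof}
For $0\le r<1$ let
\[
\psi(r):=(1-r)^2\min\big\{1,\big(\tfrac43(1-r)\big)^J\big\},\qquad\gamma:=-\frac{\psi'}{\psi},\qquad\chi:=\gamma^2\psi .
\]
Thus $\gamma=2/(1-r)$ for $r<1/4$, and $\gamma=(J+2)/(1-r)$ for $r>1/4$.

The set $D$ will consist of a thick tree, a root, a shell, and a collar. On the first three we define a function $\rr$ with values in $[0,1)$, and we put $D_b:=\{\rr\ge1/2\}$. The field $F$ will be used only where $\rr<1/2$ and in the collar.

\medskip
\noindent\emph{Step 1: the thick tree.} Put
\[
s_k:=c_1\rho_k\ell_k,\qquad V_k:=\ell_k^{\alpha}\rho_k^{2-n},
\]
where $c_1$ is a small dimensional constant. Then $V_0=1$. Since $\alpha\ge3/2$ and $\rho_{k+1}\ge2^{-1/d^2}\rho_k$,
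\begin{equation}\label{Vk}
2^{-2/d}\le V_{k+1}/V_k\le2^{-1/(2d)}.
\end{equation}

Let $B$ be alive of generation $k$, with children $B'$ and $B''$. At $x_B$ we place a copy of the junction $\Phi(Y)$, dilated by $s_k$. Its $t$ axis points from the center of the parent of $B$ towards $x_B$, or along $e_d$ if $B=B_0$. It has one outlet along $\Gamma_B$ for each alive child. We take the weights $w_\pm$ proportional to $\nu(B')$ and $\nu(B'')$. By Lemma~\ref{lem:tree}(b), the nonzero weights are bounded below. We normalize the transported field $F_0$ so that its normal component on the inlet is $(\nu(B')+\nu(B''))s_k^{-n}$.

We join each outlet to the inlet of the junction of the corresponding child, say $B'$, by a frustum along $\Gamma_B$. Let $\tau$ be arclength along its axis, and let $\zeta\in\R^n$ denote the transversal coordinates. The frustum is $\{\|\zeta\|<s(\tau)\}$, where $s$ is affine and runs from $s_k$ to $s_{k+1}$. In it we set
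\[
\rr:=\frac{\|\zeta\|}{s(\tau)},\qquad F_0:=\frac{\nu(B')}{s(\tau)^n}\Big(1,\ \frac{s'(\tau)}{s(\tau)}\,\zeta\Big).
\]
Here too $F_0\cdot\nabla\rr=0$ and $\dv(\chi(\rr)F_0)=0$.

Let $T_B$ be the union of the junction at $x_B$ and its outgoing frusta. It lies within distance $10s_k$ of $\Gamma_B$. If $c_1$ is small, Lemma~\ref{lem:tree}(c) shows that the closures of the sets $T_B$ are disjoint, except for those of a parent and its child. The latter lie on opposite sides of the hyperplane containing the inlet of the child, and they meet only in that inlet. The function $\rr$ is continuous across all the joints.

Let $V$ decrease affinely in $\tau$ from $V_k$ to $(V_k+V_{k+1})/2$ in the junction, and from that value to $V_{k+1}$ in each frustum. Define
\begin{equation}\label{uF}
u:=\psi(\rr)\,V,\qquad F:=\chi(\rr)\,F_0 .
\end{equation}
The fluxes match at the outlets. At each inlet, the flux entering the junction is at least the flux leaving the frustum, by Lemma~\ref{lem:tree}(a). Thus $\dv F\ge0$.

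We check \eqref{adm} in $T_B$. By Lemma~\ref{lem:tree}(b) and \eqref{Vk},
\[
|F_0|\approx\frac{\nu(B)}{s_k^n}\approx\frac{V_k}{\rho_ks_k},\qquad
-F_0\cdot\nabla V\gtrsim|F_0|\,\frac{V_k}{\ell_k}\approx\frac{V_k^2}{s_k^2}.
\]
Moreover,
\begin{equation}\label{grad}
|\nabla u|\approx\gamma(\rr)\,\psi(\rr)\,\frac{V_k}{s_k}.
\end{equation}
The upper bound holds because $|\nabla\rr|+|\nabla\log V|\lesssim1/s_k$ and $\gamma\ge2$. For the lower bound, differentiate in the variable $y$ of the junction or $\zeta$ of the frustum, on which $V$ does not depend. Since $F_0\cdot\nabla\rr=0$, we obtain
\[
-F\cdot\nabla u=\gamma^2\psi^2\,(-F_0\cdot\nabla V)\gtrsim|\nabla u|^2,\qquad |F|=\gamma^2\psi\,|F_0|\lesssim\frac\gamma\rho\,|\nabla u| .
\]
Where $\rr<1/2$ we have $\gamma\lesssim J$, so \eqref{adm} holds.

\medskip
\noindent\emph{Step 2: the root and the shell.} These pieces collect the current from all of $\partial\C$ and lead it to the inlet at $B_0$. We describe them in the half-plane with coordinates $t$ and $\varrho=\|z\|$. Let $\C_1:=\{\|z\|<d,\ |t|<1\}$, which contains $B_0$.

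The \emph{root} is the cylinder $\{\varrho\le s_0,\ -2\le t\le-5s_0\}$. By Lemma~\ref{lem:tree}(c), it meets the thick tree only in the inlet at $B_0$. The \emph{shell} is the closure of what remains of $\C\setminus\C_1$ after the root is removed. The two meet along $\Sigma:=\{\varrho=s_0,\ -2\le t\le-1\}$.

The profiles of both pieces in the half-plane are simple polygons. A piecewise linear homeomorphism between the boundaries of two simple polygons extends to a piecewise linear homeomorphism between the polygons. If it maps the side on the axis to the side on the axis, it induces a bi-Lipschitz map between the corresponding solids, leaving $z/\|z\|$ fixed. In this way we choose the following two parametrizations, whose constants depend only on $n$.

The root is parametrized by $\{(\tau,\zeta):0\le\tau\le1,\ \|\zeta\|\le1\}$, and we set $\rr:=\|\zeta\|$.
\begin{list}{$\bullet$}{\leftmargin=0.8cm \itemsep=0.05cm}
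\item The disc $\{\tau=0,\ \rr\le1/4\}$ goes to the base $\{t=-2,\ \varrho\le s_0\}$.
\item The ring $\{\tau=0,\ 1/4\le\rr\le1\}$ goes to $\Sigma$, with $t$ affine in $\rr$.
\item The side $\{\rr=1\}$ goes to $\{\varrho=s_0,\ -1\le t\le-5s_0\}$.
\item The face $\{\tau=1\}$ goes to the inlet at $B_0$ by a similarity.
\end{list}
In these coordinates we take $F_0:=\nu(B_0)e_\tau$ and $V:=2-\tau$, and we define $u$ and $F$ by \eqref{uF}. The estimates of Step~1 hold with $k=0$.

The shell is parametrized by $\{(y,\rr):y\in\R^n,\ \|y\|\le1,\ 1/4\le\rr\le1\}$. The face $\rr=1/4$ goes to the part of the shell on $\partial\C$, and the face $\rr=1$ goes to the part on $\partial\C_1$. The side $\|y\|=1$ goes to $\Sigma$, with the same values of $\rr$ as before. In these coordinates we take $V:=4-2\|y\|^2$ and
\[
u:=\psi(\rr)V,\qquad F:=c_2\big(C_2J^2\psi(\rr)\,y,\ -\psi'(\rr)V\big).
\]
Then $u$ is continuous across $\Sigma$. For $1/4<\rr<1/2$ we have $|\psi'|\approx J\psi$ and $\psi''\lesssim J^2\psi$. Hence
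\[
\dv F=c_2\,(nC_2J^2\psi-\psi''V)\ge0
\]
if $C_2$ is large. Also $|\nabla u|\approx J\psi$, $-F\cdot\nabla u\gtrsim J^2\psi^2$, and $|F|\lesssim J^2\psi$, so \eqref{adm} holds. Along $\Sigma\cap\{\rr<1/2\}$, the flux leaving the shell is comparable to $c_2C_2J^2\psi$, and the flux entering the root is comparable to $\chi\approx J^2\psi$. We fix $c_2$ so small that the second is the larger.

\medskip
\noindent\emph{Step 3: the collar.} The collar is $\Q\setminus\inte\C$. On $\partial\C$, the function $u$ constructed so far is $C$-Lipschitz with values in $[1,9/4]$, and $F$ enters $\C$ with normal component at least $c$. In the collar, let $u$ be affine along each ray from the origin, interpolating between these values and $h$. Let $F:=-c_3X/|X|^d$, which is divergence free.

The radial derivative of $u$ is at least $c$, and $|\nabla u|\le C$. Hence \eqref{adm} holds. If $c_3$ is small, then $\dv F\ge0$ across $\partial\C$.

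\medskip
\noindent\emph{Step 4: conclusion.} Let $D$ be the union of the collar and of the parts of the other pieces where $\rr<1$. Its complement contains the open set obtained by removing $B_0$ and the root from $\C_1$. We have proved (i).

In $T_B$ we have $\delta\approx(1-\rr)s_k$. In the root and the shell $\delta\approx1-\rr$, and in the collar $\delta\approx1$. Since $\gamma\lesssim J/(1-\rr)$, property (ii) follows from \eqref{grad} and its analogues in the other pieces. Finally,
\[
V_k\approx s_k^\alpha\rho_k^{2-n-\alpha}\le\rho^{-n}s_k^\alpha ,
\]
while $\psi(r)\le(1-r)^2$ for all $r$, and $\psi(r)\le(2/3)^J(1-r)^2$ for $r\ge1/2$. This gives (iii).
\end{proof}

\subsection{Iteration}

In $D_b$ we have no admissible field, but $u$ is very small there. We cover $D_b$ by cubes and insert a copy of the block in each of them. From now on
\[
\kappa:=c_4\,\rho J^{-2},\qquad J:=C_4\log(1/\rho),
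\]
where $c_4$ is a small dimensional constant and $C_4$ is a large one, chosen after $c_4$.

\begin{lemma}\label{lem:iterate}
There is an open set $\Omega\subset\inte\Q$ that contains all points of $\inte\Q$ near $\partial\Q$, and such that $\Q\setminus\Omega$ has interior points. It carries an admissible pair $(u,F)$ with
\begin{equation}\label{holder}
u(X)\le C_\rho\,|X-x|^\alpha,\qquad X\in\Omega,\quad x\in(\inte\Q)\setminus\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Consider the closed dyadic cubes $P$ that are maximal with respect to the condition $\ell(P)\le\kappa\dist(P,\Q\setminus D)$. Call $P$ a \emph{pocket} if it meets $D_b$, and let $U$ be the union of the pockets. The pockets have disjoint interiors and cover $D_b$. They form a locally finite family in $D$, they lie within distance $C\kappa$ of $\C$, and $\ell(P)\approx\kappa\delta$ on $P$.

Let $(u,F)$ be a pair from Lemma~\ref{lem:block}, and let $P$ be a pocket with center $x_P$. Write $P=x_P+\lambda_P\Q$, and put
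\[
a_P:=\tfrac27\,u(x_P),\qquad h_P(X):=u(x_P+\lambda_PX)/a_P,\quad X\in\partial\Q .
\]
By (ii), $\lambda_P|\nabla\log u|\lesssim\kappa J$ on $P$. Thus, if $c_4$ is small, $u\approx a_P$ on $P$, and $h_P$ is $1$-Lipschitz with values in $[3,4]$. Since $P$ meets $D_b$, property (iii) gives
\begin{equation}\label{ampl}
a_P\le C(2/3)^J\rho^{-n}\kappa^{-2}\lambda_P^\alpha\le\lambda_P^\alpha,
\end{equation}
provided that $C_4$ is large.

Let $(u^P,F^P)$ be the pair given by Lemma~\ref{lem:block} for $h_P$. Inside $P$ we replace $D$ by $x_P+\lambda_PD$, and we replace $(u,F)$ by
\[
\Big(a_P\,u^P\Big(\frac{\cdot-x_P}{\lambda_P}\Big),\ \frac{a_P}{\lambda_P}\,F^P\Big(\frac{\cdot-x_P}{\lambda_P}\Big)\Big).
\]
The new function $u$ is continuous across $\partial P$, and \eqref{adm} is invariant under this rescaling.

We check that $\dv F\ge0$ across $\partial U$. In $D\setminus U$ we have $|F|\le CJ^2\rho^{-1}u/\delta$, by \eqref{adm} and (ii). Let $\varphi\ge0$ be Lipschitz with compact support in $\inte D$. Test $\dv F\ge0$ against $\varphi\min\{1,(\epsilon^{-1}\dist(\cdot,U)-1)_+\}$ and let $\epsilon\to0$. This gives
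\[
\int_{D\setminus U}F\cdot\nabla\varphi\le C\,\frac{J^2}{\rho}\int_{\partial U}\varphi\,\frac u\delta\,d\mathcal H^n .
\]
On the other hand, by (i), the new field enters each pocket with normal component at least
\[
c\,\frac{a_P}{\lambda_P}\approx\frac{u}{\kappa\delta}=\frac1{c_4}\,\frac{J^2}{\rho}\,\frac u\delta .
\]
If $c_4$ is small, this dominates the previous boundary term, as required.

Now start from the block with $h\equiv3$, make this replacement in every pocket, repeat it in the pockets of the new blocks, and so on. Each block that appears is a copy of the model, dilated by some $\lambda$ and multiplied by some $a$. By \eqref{ampl}, $a\le\lambda^\alpha$. Moreover, $u\le4a$ throughout its cube at all later stages, and $u\ge3a$ on the boundary of that cube.

Let $\Omega$ be the union, over all blocks, of the corresponding copies of $D\setminus\bigcup_P\inte P$, with $\partial\Q$ removed. The pockets of a block are locally finite in its copy of $D$, and they stay at a distance comparable to $\lambda$ from the boundary of its cube. Hence $\Omega$ is open, and each of its points has a neighborhood that meets only finitely many blocks. It follows that $(u,F)$ is admissible in $\Omega$.

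It remains to prove \eqref{holder}. Choose a block of the latest possible stage whose cube contains both $X$ and $x$, and rescale it to the model. Since $a\le\lambda^\alpha$, it suffices to prove \eqref{holder} in these coordinates.

If $X$ is interior to a pocket $P$, then $x\notin P$, and we replace $X$ by the point of $\partial P$ on the segment $[X,x]$. This decreases $|X-x|$, and it decreases $u(X)$ by a factor of at most $4/3$. So we may assume that $X$ lies in $D$ and in the interior of no pocket. Since $x\notin\Omega$, either $x\notin D$, or $x$ lies in a pocket $P'$ at distance at least $c\,\ell(P')$ from $\partial P'$. In the first case $|X-x|\ge\delta(X)$. In the second,
\[
|X-x|\gtrsim\kappa\,\delta(x)\ge\kappa\,(\delta(X)-|X-x|).
\]
In both cases $|X-x|\gtrsim\kappa\,\delta(X)$, and (iii) gives \eqref{holder}.
\end{proof}

\subsection{End of the proof}

We may assume that $K$ is large, since otherwise the Laplacian in a ball is an example. Let
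\[
\rho:=C_5\,\frac{\log K}{K},
\]
and take $\Omega$, $u$, and $F$ from Lemma~\ref{lem:iterate}. Replace $\Omega$ by its component adjacent to $\partial\Q$.

By \eqref{adm}, Lemma~\ref{lem:matrix} applies almost everywhere to $\xi=-\nabla u$ and $\zeta=F/c$, with $K_0=CJ/\rho$. If $C_5$ is large, then $4K_0\le K$. Set $A:=K_0^{-1/2}M_1^\top$ in the general case, and $A:=M_2/(2K_0)$ in the symmetric case. Then $A$ satisfies \eqref{ell}. Since $-A^\top\nabla u$ is a positive constant multiple of $F$, we have
\[
-\dv(A^\top\nabla u)\ge0\quad\text{in }\Omega .
\]

Let $f$, $g$, and $\omega$ be as in Section~\ref{sec:PDE}. We claim that $g\le C_*u$ in $\Omega$ for some finite $C_*$. Choose $C_*$ so that $C_*u\ge\sup g$ near $\supp f$. Exhaust $\Omega$ by smooth domains $\Omega_j$ with $\overline{\Omega_j}\subset\Omega$, and let $g_j\le g$ be the corresponding solutions in $W_0^{1,2}(\Omega_j)$. The maximum principle in $\Omega_j\setminus\supp f$ gives $g_j\le C_*u$. Since $g_j\to g$, the claim follows.

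Let $E:=\pom\cap\inte\Q$, which is a compact set. For every small cube $Q$ that meets $E$, parts (b) and (c) of Lemma~\ref{lem:green}, together with \eqref{holder}, give
\[
\omega(Q)\le CK^2\ell(Q)^{d-2}\sup_{4Q}g\le C_{\rho,f}\,\ell(Q)^{d-2+\alpha}.
\]
Also $\omega(E)>0$. Otherwise, by Lemma~\ref{lem:green}(a), $g$ would be a nonzero nonnegative supersolution in $\inte\Q$ that vanishes on an open set, which contradicts the strong maximum principle. By Lemma~\ref{lem:frostman},
\[
\dim\omega_L\ge d-2+\alpha\ge n+1-\rho^n=n+1-C_5^n\Big(\frac{\log K}K\Big)^n .
\]
This completes the proof of Theorem~\ref{thm:lower}. \qed

\end{document}
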